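\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nm}{n_{\max}}
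\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Invariant tori of positive Gaussian measure]
{Invariant tori of positive Gaussian measure for higher order cubic Schr\"odinger equations in negative Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time transport of the Gaussian measures $\mu_s$ by the renormalized cubic nonlinear Schr\"odinger equation with dispersion of order $\al\ge 400d$, on the circle and on almost every flat torus of dimension $d\ge2$. For every $s>-\al/30$, we show that full-dimensional invariant tori fill a set of positive $\mu_s$-measure. The actions on these tori need not decay, and may grow polynomially. In particular, the white noise is invariant but not ergodic. The proof is a KAM iteration in norms which measure the modulation of each monomial and whose weights are adapted, scale by scale, to the random small divisors.
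\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper concerns the behavior, for all times, of random solutions to the renormalized cubic nonlinear Schr\"odinger equation (NLS) on $\T^d=(\R/2\pi\Z)^d$:
\begin{equation}\label{NLS}
i\partial_t u=(-\Delta_Q)^{\al/2}u+\iota\Big(|u|^2-2\fint_{\T^d}|u|^2dx\Big)u,\qquad \iota=\pm1 .
\end{equation}
Here $Q$ is a positive definite quadratic form on $\R^d$, which fixes the shape of the flat torus, and $(-\Delta_Q)^{\al/2}$ has symbol $\lambda_n=Q(n)^{\al/2}$. When $\al$ is an even integer, this is a differential operator. The data are distributed according to the law $\mu_s$ of
\begin{equation}\label{series}
\sum_{n\in\Z^d}\frac{g_n}{\jb{n}^s}\,e^{in\cdot x},
\end{equation}
where $\jb{n}=(1+|n|^2)^{1/2}$ and the $g_n$ are independent complex Gaussians with $\mathbb E|g_n|^2=1$. The series lies in $H^\s$ exactly when $\s<s-\frac d2$. The measure $\mu_0$ is the white noise.

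Following Tzvetkov \cite{Tz}, the measures $\mu_s$ have been shown to be quasi-invariant under many dispersive flows. For $d=1$ and $\al=4$, this is due to Oh and Tzvetkov \cite{OTz} and to Oh, Sosoe, and Tzvetkov \cite{OST} above $L^2$, and to Oh and Seong \cite{OS} for $s>\frac3{10}$. Oh, Tzvetkov, and Wang \cite{OTzW} proved that $\mu_0$ is invariant, and Forlano and Tolomeo \cite{FT} treated general $\al>2$ below $L^2$. These are statements about each finite time. They leave open whether the solution eventually forgets its data. The question is sharpest for the white noise: the mass, the momentum, and the energy then diverge almost surely, even after subtracting their means, so no classical conservation law prevents ergodicity.

The natural obstruction to ergodicity is a set of invariant tori of positive measure. Such tori must involve all the Fourier modes, with actions $|u_n|^2$ of size $\jb{n}^{-2s}$. Bourgain \cite{BO05} constructed full-dimensional tori for NLS on the circle with a convolution potential as an external parameter, with actions decaying like $e^{-\sqrt{|n|}}$. Cong \cite{Cong} reached $e^{-\log^\kappa|n|}$, $\kappa>2$. See also \cite{BMP} for sparse tori of finite regularity, and \cite{BCGP} for measure estimates in Gevrey classes. Without external parameters, infinite-dimensional tori were found by Bernier, Gr\'ebert, and Robert \cite{BGR}, and tori with full support by Bernier and Procesi \cite{BP}. Kuksin \cite[Problem 7.1]{Kuk} asked for actions decaying like some power of $|n|$; see \cite{TL,WY} for recent discussions of this question. For the white noise, the actions do not decay at all. We know of no earlier construction of invariant tori of this kind for a non-integrable PDE.

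We construct them when the dispersion is of sufficiently high order. Throughout the paper, we assume that
\begin{equation}\label{NR}
\al\ge400d\qquad\text{and}\qquad
|\lambda_{n_1}-\lambda_{n_2}+\lambda_{n_3}-\lambda_{n_4}|\ge c_0\max_i|n_i|^{4\al/5}
\end{equation}
for some $c_0>0$, whenever $n_1-n_2+n_3=n_4$ and $n_1,n_3\ne n_4$. By Lemma \ref{LEM:phase}, the second condition holds for every $Q$ if $d=1$ and for almost every $Q$ if $d\ge2$. We set $q=\al/30$ and work in the space of distributions
\[
X=\big\{u:\ \jb{n}^{-q-d-1}u_n\to0\big\},\qquad \|u\|_X=\sup_n\jb{n}^{-q-d-1}|u_n|,
\]
where $u_n$ denotes the $n$th Fourier coefficient. This space supports $\mu_s$ for $s>-q$. Proposition \ref{PROP:app} provides a local flow $\Phi_t$ for \eqref{NLS} on $X$, which is the continuous extension of the flow on smooth functions.

\begin{definition}
A \emph{full-dimensional invariant torus} is the image of a continuous injection $U:\T^{\Z^d}\to X$ such that
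\[
\Phi_t(U(\theta))=U(\theta-t\omega)\qquad\text{for all }t\in\R,\ \theta\in\T^{\Z^d},
\]
where the frequencies $(\omega_n)_{n\in\Z^d}$ are linearly independent over $\mathbb Q$. Here $\T^{\Z^d}$ carries the product topology.
\end{definition}

Every solution on such a torus is global and almost periodic in time. Our main result is the following.

\begin{theorem}\label{THM:1}
Assume \eqref{NR}, and let $s>-\al/30$. There is a compact set $K\subset X$ with $\mu_s(K)>0$ which is a union of full-dimensional invariant tori of \eqref{NLS}. Every solution in $K$ satisfies
\begin{equation}\label{energy}
\sup_{t\in\R}\ \sum_{n\in\Z^d}\jb{n}^{2s}\Big||u_n(t)|^2-|u_n(0)|^2\Big|\le1 .
\end{equation}
Moreover, $K$ carries an invariant probability measure with bounded density with respect to $\mu_s$.
\end{theorem}

\begin{corollary}\label{COR:white}
Assume \eqref{NR}. The flow of \eqref{NLS} is global almost surely with respect to the white noise. The white noise is invariant under this flow and is not ergodic.
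\end{corollary}

Both statements follow from a theorem on general variances, in which the probability is close to one.

\begin{theorem}\label{THM:2}
Assume \eqref{NR}. Given $\dl>0$, $C_0\ge1$, and $s_1\ge0$, there is $\eps>0$ with the following property. Suppose that, for all $n,n'\in\Z^d$,
\begin{equation}\label{profile}
0<a_n\le\eps,\qquad a_{n'}\le C_0\Big(1+\frac{\jb{n}}{\jb{n'}}\Big)^{s_1}a_n,\qquad a_n\le\s_n\le a_n\jb{n}^q,
\end{equation}
and let $\mu$ be the law of $\sum_n\s_ng_ne^{in\cdot x}$. Then there are a compact union $K\subset X$ of full-dimensional invariant tori and an invariant probability measure $\nu$ on $K$ such that $\nu\le(1+\dl)\mu$. Each torus has the form $U_n(\theta)=\sqrt{I_n}\,e^{i\theta_n+\xi_n(\theta)}$, with $I_n>0$ and
\begin{equation}\label{close}
\sum_n|\xi_n(\theta)|\le\dl,\qquad \sum_n\s_n^{-2}\big||U_n(\theta)|^2-I_n\big|\le\dl .
\end{equation}
\end{theorem}

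In particular, $\mu(K)\ge1-\dl$. The theorem applies to $\s_n=\eps\jb{n}^{-s}$ for every $s\ge-q$: take $a_n=\s_n$ if $s\ge0$ and $a_n=\eps$ otherwise. Thus a small multiple of \eqref{series} gives an almost periodic solution with probability close to one.

Let us describe the proof. We run Arnold's iteration \cite{Ar} for the truncated equation, uniformly in the truncation, with the actions as parameters as in \cite{KP}. There are two main difficulties.

The first is that the Hamiltonian diverges on the tori. We measure the perturbation with the $-\frac12$ power of the modulation, and the generating functions with the $+\frac12$ power. These norms are compatible with the Poisson bracket, and the first is finite by \eqref{NR}. This is a Hamiltonian counterpart of the Fourier restriction norms of \cite{BO93} and of the infinite normal form reductions in \cite{OST,OS}.

The second is that the dispersion gains only a fixed power of each frequency. A Diophantine condition in infinite dimensions costs a power of each frequency at every step of the iteration, and so it exhausts this gain. Instead, we lower the weight of a harmonic only when its divisor is actually small at the current scale, and then pass to the largest subadditive minorant. The weight at a given scale is determined by the actions up to the precision of the previous scale. The next small divisors depend on finer digits of the actions. A first moment computation therefore shows that the total loss is bounded (Lemmas \ref{LEM:lower} and \ref{LEM:prob}).

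Weights on harmonics in infinite-dimensional KAM theory go back to \cite{FSW,Pos}, and rapidly increasing frequencies were exploited in \cite{CP}. Ordering an iteration by the size of the divisors is familiar from the renormalization group approach \cite{BGK}. The use of non-rectangular tori to remove four-wave resonances is taken from Bernier and Camps \cite{BC}.

\begin{remark}
The sum in \eqref{energy} controls the change of the $H^s$-energy, which is the quantity estimated on bounded time intervals in proofs of quasi-invariance. In the setting of Theorem \ref{THM:2}, we have $|\nu(A)-\mu(A)|\le\dl$ for every Borel set $A$. Hence
\[
\sup_{t\in\R}\ \big|\mu\{u\in K:\Phi_t(u)\in A\}-\mu(A)\big|\le2\dl .
\]
\end{remark}

\begin{remark}
In the defocusing case, the Gibbs measure at inverse temperature $\beta$ is equivalent to the Gaussian measure with variances $(\beta(1+\lambda_n))^{-1}$. Taking $a_n=\s_n=\min(\eps,(\beta(1+\lambda_n))^{-1/2})$ shows that it too gives positive mass to almost periodic solutions, in every dimension. At this regularity the renormalization only multiplies the solution by a periodic function of time, so the same holds for the unrenormalized equation.
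\end{remark}

\begin{remark}
We have not optimized the numbers $400$ and $30$, but the argument does need high order dispersion. It does not cover the fourth order equation of \cite{OS,OTzW}, for which we do not know whether the white noise is ergodic. It also says nothing about the dynamics outside $K$.
\end{remark}

\subsection{Organization}
Section \ref{SEC:not} fixes the notations and verifies \eqref{NR}. In Section \ref{SEC:pf}, we deduce the main results from two propositions on the truncated dynamics. The first, on approximation, is proved in Section \ref{SEC:app}. The second, on the existence of tori, is proved in Section \ref{SEC:NF}.

\section{Notations and the phase function}\label{SEC:not}

Let $\Gamma$ be the set of $\bar n=(n_1,\dots,n_4)\in(\Z^d)^4$ with $n_1-n_2+n_3=n_4$ and $n_1,n_3\ne n_4$. We write
\[
\phi(\bar n)=\lambda_{n_1}-\lambda_{n_2}+\lambda_{n_3}-\lambda_{n_4},\qquad \nm=\max_i|n_i|\ge1 .
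\]
Note that $\sum_\Gamma\nm^{-\kappa}<\infty$ for $\kappa>3d$. We set $w_n=2\jb{n}^{d+1}$, so that $\sum_n w_n^{-1}<\infty$.

Let $\Z_N=\{n\in\Z^d:|n|\le N\}$, let $P_N$ be the projection onto these frequencies, and identify $P_NX$ with $\C^{\Z_N}$. Write $I_n(z)=|z_n|^2$. The truncated equation is $i\dot z_n=\partial_{\bar z_n}H$, where $H=h_*+R_*$ and
\begin{equation}\label{Ham}
h_*(I)=\sum_{n\in\Z_N}\Big(\lambda_nI_n-\frac\iota2I_n^2\Big),\qquad
R_*=\frac\iota2\sum_{\bar n\in\Gamma,\ \nm\le N}z_{n_1}\bar z_{n_2}z_{n_3}\bar z_{n_4}.
\end{equation}
We denote by $\Phi^N_t(u)$ its solution with data $P_Nu$, and we set $\Phi_t^\infty=\Phi_t$.

A \emph{harmonic} is a finitely supported $k:\Z^d\to\Z$. Put $|k|=\sum_n|k_n|$ and $w^k=\prod_nw_n^{|k_n|}$. The \emph{letters} of $k$ are the frequencies $n$, each repeated $|k_n|$ times. We write $z^k=\prod_nz_n^{k_n^+}\bar z_n^{k_n^-}$, where $k_n^\pm$ are the positive and negative parts, and $e_n$ for the unit harmonics. We call $k$ \emph{admissible} if $\sum_nk_n=0$ and $\sum_nnk_n=0$. A nonzero admissible $k$ with $|k|\le5$ equals $e_{n_1}-e_{n_2}+e_{n_3}-e_{n_4}$ for some $\bar n\in\Gamma$. We call such a $k$ \emph{quartic}.

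\begin{lemma}\label{LEM:phase}
Let $\al\ge400d$. Then \eqref{NR} holds for every $Q$ if $d=1$, and for almost every $Q$ if $d\ge2$.
\end{lemma}

\begin{proof}
Fix $\bar n\in\Gamma$. By symmetry, assume that $|n_1|=\nm$. Let $\ell=\R n_1$, and let $\phi_\ell$ be the sum of the terms $(-1)^{i+1}|n_i|^\al$ with $n_i\in\ell$. We claim that
\begin{equation}\label{line}
|\phi_\ell|\ges\nm^{\al-2}.
\end{equation}
Suppose that all four vectors lie on $\ell$. Then $|\phi_\ell|$ is the integral of $(|x|^\al)''$ at $x=n_1+y+y'$ over a rectangle with a corner at $y=y'=0$ and sides $|n_2-n_1|,|n_4-n_1|\ge1$. The part with $|y|,|y'|\le\frac14$ gives \eqref{line}. Otherwise, $\ell$ contains $n_1$ and at most one other $n_i$. The claim is clear unless there is such an $n_i$ with $i$ even, say $i=2$. If $n_2=-n_1$, then $n_4-n_3=2n_1$ forces $n_4=n_1$, which is excluded. So $|n_2|\le|n_1|-1$, and \eqref{line} follows. This settles the case $d=1$.

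Let $d\ge2$, and let $Q$ range over a compact ball of positive definite forms. The function $F(Q)=\nm^{-\al}\phi(\bar n)$ is bounded in $C^4$, uniformly in $\bar n$. For each of the at most three $n_i\notin\ell$, choose a unit vector $\zeta_i\perp n_i$ with $|\zeta_i\cdot n_1|\ge\nm^{-1}$. This is possible because $n_1$ and $n_i$ span a parallelogram of area at least $1$. Differentiation in the direction of the form $(\zeta_i\cdot x)^2$ annihilates the term $Q(n_i)^{\al/2}$. After all these differentiations only the terms on $\ell$ survive. By \eqref{line}, the resulting derivative of $F$ has size $\ges\eta:=\nm^{-14}$ at every $Q$.

By polarization, each $Q$ is therefore the center of a ball of radius $\sim\eta$ on which $|\partial_B^pF|\ges\eta$, for a fixed unit direction $B$ and a fixed $p\le3$. Recall that if $|f^{(p)}|\ge\eta$ on an interval and $p\ge1$, then $|\{|f|\le\dl\}|\le C_p(\dl/\eta)^{1/p}$; see \cite{CCW}. By Fubini's theorem and a covering argument, for $\dl\ll\eta$ we obtain
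\[
|\{Q:|F(Q)|\le\dl\}|\les\dl^{1/3}\eta^{-4/3}\le\dl^{1/3}\nm^{19}.
\]
With $\dl=c\,\nm^{-9d-60}$, the sum of these measures over $\Gamma$ is $O(c^{1/3})$. Letting $c\to0$ proves the lemma, since $\al-9d-60\ge4\al/5$.
\end{proof}

\section{Proof of the main results}\label{SEC:pf}

\subsection{Truncated dynamics}

We first state the local theory.

\begin{proposition}\label{PROP:app}
Let $B\ge1$ and $T=cB^{-90}$, with $c>0$ small. For $\|u\|_X\le B$, there is a solution $\Phi_t(u)$ of \eqref{NLS} on $[-T,T]$ with data $u$, which is the classical solution when $u$ is smooth. The map
\[
(u,N)\longmapsto\big(\Phi^N_t(u)\big)_{|t|\le T}
\]
is continuous from $\{\|u\|_X\le B\}\times(\N\cup\{\infty\})$ to $C([-T,T];X)$, and $\|\Phi^N_t(u)\|_X\le B+1$.
\end{proposition}

Since the truncated flows have the group property, these local solutions glue to a maximal flow $\Phi_t$. On each compact interval of existence, $\Phi_t(u)$ is the limit of $\Phi^N_t(u)$, and also of the smooth solutions $\Phi_t(P_Nu)$.

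\subsection{Tori for the truncated dynamics}

Assume \eqref{profile}, and let $\mu_N=(P_N)_*\mu$. Under $\mu_N$, the actions $I_n$ are independent exponential variables with means $\s_n^2$, and the angles are independent and uniform. Given $0<\dl<\frac1{10}$, we fix $M\ge1$, depending only on $d$ and $\dl$, such that
\begin{equation}\label{defA}
\A=\Big\{I:\ \frac{\s_n^2}{Mw_n}\le I_n\le Mw_n\s_n^2\ \text{ for all }n\in\Z_N\Big\}
\end{equation}
has probability at least $1-\dl/2$.

\begin{proposition}\label{PROP:tori}
Let $\eps$ be small in terms of $d,\al,Q,\dl,C_0,s_1$. For each $N$, there are a Borel set $\G\subset\A$ of probability at least $1-\dl$, a Borel map $\omega:\G\to\R^{\Z_N}$, and an injective Borel map $\Psi:\{z:I(z)\in\G\}\to\C^{\Z_N}$ preserving the Lebesgue measure, with the following properties. For $I\in\G$, let $U_I(\theta)=\Psi\big((\sqrt{I_n}e^{i\theta_n})_n\big)$.
\begin{itemize}
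\item[(i)] We have $U_{I,n}(\theta)=\sqrt{I_n}e^{i\theta_n+\xi_n(\theta)}$, and \eqref{close} holds.
\item[(ii)] The Fourier coefficients in $\theta$ satisfy $\sum_kw^k|\widehat U_{I,n}(k)|\le C_n$.
\item[(iii)] We have $|\omega_n(I)-\lambda_n|\le I_n+1$. For each harmonic $k\ne0$, we have $|k\cdot\omega(I)|\ge c_k>0$ if $N\ge N_k$.
\item[(iv)] We have $\|\Phi^N_t(U_I(\theta))-U_I(\theta-t\omega(I))\|_X\le1/N$ for all $\theta$ and $|t|\le N$.
\end{itemize}
The numbers $C_n$, $c_k$, and $N_k$ do not depend on $N$ or $I$.
\end{proposition}

\subsection{Proof of Theorem \ref{THM:2}}

We regard each $U_I$ as a map from $\T^{\Z^d}$ to $X$. By (i) and \eqref{defA}, all these maps take values in one compact set
\[
\mathcal C=\{u:|u_n|\le C\jb{n}^{q+(d+1)/2}\}\subset X .
\]
Only finitely many $k$ have $w^k$ below a given bound. Hence (ii) shows that each coordinate is equicontinuous in $\theta$, and the maps $U_I$ form a precompact set in $C(\T^{\Z^d};X)$. Each $I_n$ and each $\omega_n$ is bounded as well.

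Consider all the limits $(I,\omega,U)$ of triples $(I,\omega(I),U_I)$ along sequences $N\to\infty$, where $I$ and $\omega$ converge coordinatewise. By a diagonal argument they form a compact family. Hence the union $K$ of the images of the maps $U$ is compact.

For each limit, $I_n>0$ by \eqref{defA}, the bounds \eqref{close} hold by Fatou's lemma, and $\omega$ is rationally independent by (iii). By (iv) and Proposition \ref{PROP:app}, we have $\Phi_t(U(\theta))=U(\theta-t\omega)$ for $|t|\le T$, where $T$ depends only on $\mathcal C$. By iteration, this holds for all $t$.

Suppose that $U(\theta)=U(\theta')$. Applying the flow and using the density of $\{t\omega\}_{t\in\R}$ in $\T^{\Z^d}$, we obtain $U(\cdot+\theta'-\theta)=U$. The Fourier coefficient $\widehat U_n(e_n)=\sqrt{I_n}\int e^{\xi_n}d\theta$ is nonzero, so $\theta'_n=\theta_n$ for every $n$. Thus $U$ is injective.

Let $\nu_N$ be the image under $\Psi$ of $\mu_N$ conditioned on $\{I\in\G\}$. The density of $\mu_N$ is proportional to $\exp(-\sum_n\s_n^{-2}|z_n|^2)$. Since $\Psi$ is injective and preserves the Lebesgue measure, \eqref{close} gives
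\[
\nu_N\le e^\dl(1-\dl)^{-1}\mu_N .
\]
The measures $\nu_N$ are supported in $\mathcal C$. Let $\nu$ be a weak limit along a subsequence. It is supported in $K$, and $\nu\le e^\dl(1-\dl)^{-1}\mu$ because $\mu_N\to\mu$ weakly.

Finally, let $f\in C_b(X)$ and $|t|\le T$. By (iv) and Proposition \ref{PROP:app}, the difference $f(\Phi_t(U_I(\theta)))-f(U_I(\theta-t\omega(I)))$ tends to zero uniformly as $N\to\infty$. Integrating in $\theta$ and $I$, we obtain $\int f\circ\Phi_t\,d\nu=\int f\,d\nu$. Hence $\nu$ is invariant. Renaming $\dl$ completes the proof. \qed

\subsection{Proofs of Theorem \ref{THM:1} and Corollary \ref{COR:white}}

Let $s>-q$. Apply Theorem \ref{THM:2} with $\dl=\frac12$, $C_0=1$, $s_1=\max(s,0)$, and
\[
a_n=\min(\eps,\jb{n}^{-s_1}),\qquad \s_n=\min(\eps\jb{n}^q,\jb{n}^{-s}).
\]
We have $\s_n\le\jb{n}^{-s}$, with equality for all but finitely many $n$. Hence $\mu\le C\mu_s$, which gives $\nu\le C\mu_s$ and $\mu_s(K)>0$. The bound \eqref{energy} follows from \eqref{close}. This proves Theorem \ref{THM:1}.

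For the corollary, we first use Bourgain's argument \cite{BO94}. The truncated flow preserves $(P_N)_*\mu_0$, by Liouville's theorem and the conservation of mass. By Proposition \ref{PROP:app}, the probability that $\|\Phi^N_t(u)\|_X>B+1$ for some $|t|\le T_0$ is therefore $\les(1+T_0)B^{90}e^{-cB^2}$, uniformly in $N$. By Fatou's lemma, outside a set of this probability the bound $B+1$ holds for infinitely many $N$. Proposition \ref{PROP:app} then continues the solution to $[-T_0,T_0]$. Thus the flow is almost surely global, and invariance passes to the limit by dominated convergence.

The set $K$ of Theorem \ref{THM:1} with $s=0$ is invariant and has positive measure. As it is bounded in $X$, we have $\mu_0(K)<1$. Hence $\mu_0$ is not ergodic. \qed

\section{On the approximation by the truncated dynamics}\label{SEC:app}

In this section we prove Proposition \ref{PROP:app}. We remove the resonant term by a gauge transform, in the spirit of \cite{TT,OTzW}, and use Young integration as in \cite{CG}. Write
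\[
u_n(t)=e^{-i\lambda_nt+i\iota\Theta_n(t)}y_n(t),\qquad \Theta_n(t)=\int_0^t|y_n|^2dt' .
\]
With $y=u(0)+Y$, the equation becomes
\begin{equation}\label{Duh}
Y_n(t)=-i\iota\sum_{\bar n\in\Gamma,\ n_4=n}\int_0^te^{-i\phi(\bar n)t'}f_{\bar n}(t')\,dt',
\end{equation}
where
\[
f_{\bar n}=e^{i\iota(\Theta_{n_1}-\Theta_{n_2}+\Theta_{n_3}-\Theta_{n_4})}y_{n_1}\bar y_{n_2}y_{n_3}.
\]
For the truncated equation, we replace $u(0)$ by $P_Nu(0)$ and restrict the sum to $\nm\le N$. We solve \eqref{Duh} in the unit ball of the norm $\|Y\|=\sum_n\|Y_n\|_{C^{3/5}([-T,T])}$, where $T\le1$.

Young's inequality \cite{Y} states that $\|\int_0^tf\,dg\|_{C^{3/5}}\les\|f\|_{C^{3/5}}[g]_{C^{3/5}}$, where $[g]$ is the H\"older seminorm. For $g=e^{-i\phi t}/\phi$, we have $[g]_{C^{3/5}}\les T^{1/15}|\phi|^{-1/3}$.

Put $\Lambda=B\nm^{q+d+1}$. On the unit ball, $\|y_{n_i}\|_{C^{3/5}}\les\Lambda$ and $\|\Theta_{n_i}\|_{C^1}\les\Lambda^2$. Hence $\|f_{\bar n}\|_{C^{3/5}}\les\Lambda^5$, and $Y\mapsto f_{\bar n}$ is Lipschitz into $C^{3/5}$ with constant $O(\Lambda^6)$. By \eqref{NR}, both the size and the Lipschitz constant of the right-hand side of \eqref{Duh} are at most
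\[
CT^{1/15}B^6\sum_{\Gamma}\nm^{6(q+d+1)-4\al/15}\les T^{1/15}B^6 .
\]
The sum converges since $6(q+d+1)+3d\le\frac\al5+15d<\frac{4\al}{15}$. For $T=cB^{-90}$ we thus have a contraction, uniformly in $N\le\infty$.

For fixed $Y$, the right-hand side of \eqref{Duh} is continuous in $(u(0),N)$ by dominated convergence. Hence so is the fixed point. Each $u_n(t)$ is then jointly continuous in $(t,u(0),N)$. Since $|u_n(t)|\le|u_n(0)|+1$, this gives continuity in $X$ and the bound $B+1$.

If $(u_n(0))_n\in\ell^1$, the solution stays bounded in $\ell^1$, so it is the classical solution in the Wiener algebra. Smoothness persists for such solutions. \qed

\section{Normal form reductions}\label{SEC:NF}

In this section we prove Proposition \ref{PROP:tori}. We fix $N$, and all harmonics are supported in $\Z_N$. Implicit constants may depend on $d,\al,Q,\dl,C_0,s_1$. They do not depend on $\eps$, $N$, the level $j$, or the cell. We repeatedly use the smallness of $\eps$ to absorb constants and logarithms.

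\subsection{Notations: cells and norms}

For $j\ge-2$, set
\[
b_j=\eps^{2(1.02)^{j+2}},\qquad L_j=\log(1/b_j),\qquad \gamma_j=b_jL_j^3,\qquad t_j=0.009\,L_j .
\]
Let $\tau_0=2$ and $\tau_{j+1}=\tau_j-2/L_j$, so that $\tau_j\ge1$ for all $j\ge0$.

Let $\ell_j$ be the power of $2$ in $(b_j/16,b_j/8]$. A \emph{cell of level $j\ge0$} is a product over $n\in\Z_N$ of intervals $[m_n\ell_j,(m_n+1)\ell_j)$, with integers $m_n\ge0$. Write
\[
D(c,b)=\{I\in\C^{\Z_N}:|I-c|_\infty<b\},\qquad \D(c,b)=\{z\in\C^{\Z_N}:I(z)\in D(c,b)\}.
\]
If $c_j$ and $c_{j-1}$ are the centers of nested cells of levels $j$ and $j-1$, then $D(c_j,b_j)\subset D(c_{j-1},b_{j-1}/4)$.

We use the radii
\begin{equation}\label{radii}
r_{n,j}=w_np_n\max\big(a_n,b_{j-2}^{1/2}\big),\qquad p_n=2(Mw_n)^{1/2}\jb{n}^q .
\end{equation}
They are nonincreasing in $j$. If $c$ is the center of a cell of level $j$ which meets $\A$, then
\begin{equation}\label{radii2}
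|I_n|\le r_{n,j}^2\ \text{ on }D(c,b_j),\qquad\text{and}\qquad r_{n,j}^2\ge b_j .
\end{equation}
A letter $n$ is \emph{large} at level $j$ if $a_n^2\ge b_{j-1}$, and \emph{small} otherwise. For a small letter,
\begin{equation}\label{shrink}
\big(r_{n,j+1}/r_{n,j}\big)^6=(b_{j-1}/b_{j-2})^3\le b_j^{0.057}.
\end{equation}

A \emph{weight} is a nonnegative subadditive function $\rho$ on harmonics with $\rho(0)=0$. We start from $\rho_0(k)=\log w^k$, which satisfies
\[
\sum_ke^{-\rho_0(k)}\le C_*:=\prod_{n\in\Z^d}\frac{1+w_n^{-1}}{1-w_n^{-1}}<\infty .
\]
We will construct weights $\rho_0=\rho_1\ge\rho_2\ge\cdots$, where $\rho_j$ depends only on the cell of level $j-1$.

The construction takes place separately in each cell of level $0$ which meets $\A$. With $c_0$ now denoting its center, the \emph{modulation weight} is
\[
m(k)=\big(1+|k\cdot\nabla h_*(c_0)|\big)^{1/2}.
\]
It is the same at all levels, and it satisfies
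\begin{equation}\label{Peetre}
m(k+l)^e\le m(k)\,m(l)^e\qquad\text{for }e\in\{-1,0\}.
\end{equation}

We consider series $F=\sum_kF_k(I)z^k$ whose coefficients are holomorphic on a polydisc $D$. For $e\in\{-1,0,1\}$, the \emph{level $j$ norm on $D$} is
\[
\|F\|_e=\sum_km(k)^eW_j(k)\sup_D|F_k|,\qquad W_j(k)=e^{\tau_j|k|+6\rho_j(k)}\prod_nr_{n,j}^{|k_n|}.
\]
These norms are nonincreasing in $j$.

The Poisson bracket is $\{F,G\}=-i\sum_n(\partial_{z_n}F\,\partial_{\bar z_n}G-\partial_{\bar z_n}F\,\partial_{z_n}G)$. For functions $f,g$ of the actions,
\begin{equation}\label{bracket}
\{fz^k,gz^l\}=-i\Big(f\,k\cdot\nabla g-g\,l\cdot\nabla f+fg\sum_n\frac{k_n^+l_n^--k_n^-l_n^+}{I_n}\Big)z^kz^l .
\end{equation}
Here $z^kz^l=z^{k+l}\prod_nI_n^{o_n}$, with $2o_n=|k_n|+|l_n|-|k_n+l_n|$. The $n$th term of the sum vanishes unless $o_n\ge1$, so the coefficients remain holomorphic. Brackets preserve the admissibility of harmonics.

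\begin{lemma}\label{LEM:Lie}
Let $c$ be the center of a cell of level $j$ which meets $\A$, and write $b=b_j$, $L=L_j$. Let $\|\cdot\|_e$ be the level $j$ norm on $D(c,b)$, and let $\|\cdot\|_e'$ be the level $j+1$ norm on $D(c,b/2)$. Suppose that $\chi$ is real-valued, contains only harmonics with $|k|\le L^2$, and satisfies $\|\chi\|_1\le b^{3/2}$.

Then the time-one map $\Xi$ of its Hamiltonian flow embeds $\D(c,b/2)$ symplectically into $\D(c,b)$. With $\ad F=\{F,\chi\}$, we have
\begin{equation}\label{Lie}
\|\ad^pF\|_e'\le p!\,\big(CL^3b^{-1}\|\chi\|_1\big)^p\|F\|_e,\qquad p\ge1,\quad e\in\{-1,0\},
\end{equation}
and $F\circ\Xi=\sum_{p\ge0}\ad^pF/p!$.
\end{lemma}

\begin{proof}
Along the flow, $\dot I_n=i\sum_kk_n\chi_kz^k$. By \eqref{radii2}, this is at most $L^2b^{3/2}\ll b$ in modulus, which proves the first assertion.

By \eqref{radii2} and the subadditivity of $\rho_j$,
\[
W_j(k+l)\sup\prod_n|I_n|^{o_n}\le W_j(k)W_j(l).
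\]
The same holds with any $\tau\ge0$ in place of $\tau_j$. Removing one factor $I_n$ from the left costs at most a factor $r_{n,j}^{-2}\le b^{-1}$ on the right.

Restrict $F$ to the radius $3b/4$. Pass in $p$ equal steps to the radius $b/2$, and from $\tau_j$ to $\tau_j-1/L$, taking one bracket at each step. Let $k$ be a harmonic of $\chi$, and $l$ a harmonic of the other factor. By Cauchy's estimate, the derivative $k\cdot\nabla$ on the other factor costs $4pL^2/b$. The derivative $l\cdot\nabla$ on $\chi_k$ costs $4|l|/b$, and the last term in \eqref{bracket} costs $L^2|l|/b$. The decrease of $\tau$ absorbs $|l|$ at the cost $pL$. In view of \eqref{Peetre}, each step multiplies the norm by at most $CpL^3b^{-1}\|\chi\|_1$. Since $p^p\le e^pp!$ and the radii and weights do not increase, \eqref{Lie} follows.

The same estimate holds with the radius $2b/3$ in place of $b/2$. For fixed $N$, it controls $\ad^pF$ pointwise along the trajectories. Hence the remainder in Taylor's formula tends to zero.
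\end{proof}

\subsection{Small divisors}

The following lemma lowers a weight on a set of small total mass.

\begin{lemma}\label{LEM:lower}
Let $\rho$ be a weight, let $t>0$, and let $\Ss$ be a set of harmonics with $\sum_{k\in\Ss}e^{-\rho(k)}\le e^{-2t}$. There is a weight $\rho'\le\rho$ such that $\rho'\le\rho-t$ on $\Ss$ and
\[
\sum_ke^{-\rho'(k)}\le(1-e^{-t})^{-1}\sum_ke^{-\rho(k)} .
\]
\end{lemma}

\begin{proof}
Define
\[
\rho'(k)=\inf\Big\{\rho(k^0)+\sum_{i=1}^p\big(\rho(k^i)-t\big):\ p\ge0,\ k=k^0+\dots+k^p,\ k^1,\dots,k^p\in\Ss\Big\}.
\]
Since $\rho\ge2t$ on $\Ss$, we have $\rho'\ge0$. Subadditivity follows by adding two decompositions, and the two upper bounds on $\rho'$ are immediate. Bounding a supremum by a sum, we obtain
\[
\sum_ke^{-\rho'(k)}\le\sum_{k^0}e^{-\rho(k^0)}\sum_{p\ge0}\Big(e^t\sum_{k\in\Ss}e^{-\rho(k)}\Big)^p ,
\]
which gives the last assertion.
\end{proof}

We now describe the induction. Certain cells will be called \emph{regular}. At level $0$, these are the cells which meet $\A$. A regular cell of level $j$ will be contained in regular cells of all lower levels, and we denote the centers of these cells by $c_0,\dots,c_j$. To it we attach maps $\Xi_0,\dots,\Xi_j$ as in Lemma \ref{LEM:Lie}, where $\Xi_i$ depends only on the cell of level $i$, and a weight $\rho_{j+1}$. With $\Psi_j=\Xi_0\circ\dots\circ\Xi_j$, the following will hold.
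\begin{itemize}
\item[(A$_j$)] On $\D(c_j,b_j/2)$, we have $H\circ\Psi_j=h_j+R_j$, where $h_j=h_*+g_0+\dots+g_j$. Each $g_i(I)$ is real for real $I$, and is holomorphic and bounded by $b_i^{5/2}$ on $D(c_i,b_i/2)$. The series $R_j$ contains only nonzero admissible harmonics.
\item[(B$_j$)] In the level $j+1$ norm on $D(c_j,b_j/2)$,
\[
\|R_j\|_{-1}\le b_{j+1}^{5/2},\qquad \|z_n\circ\Psi_j\|_0\le W_0(e_n)\prod_{i\le j}(1+b_i^{1/4}).
\]
\item[(C$_j$)] We have $\sum_ke^{-\rho_{j+1}(k)}\le C_*\prod_{i\le j}(1-e^{-t_i})^{-1}\le2C_*$.
\end{itemize}

By (A$_j$) and Cauchy's estimate, the function $g=h_j-h_*$ satisfies
\begin{equation}\label{Hess}
|\nabla g|_\infty\le\sum_i4b_i^{3/2}\le\eps^2,\qquad
|\nabla^2g(v,v')|\le\tfrac1{10}|v|_\infty|v'|_\infty
\end{equation}
on $D(c_j,b_j/4)$.

We also note that $|I_n|\les\eps^2\jb{n}^{2q+d+1}$ on $D(c_0,b_0)$. Let $k$ be a quartic harmonic, associated with $\bar n\in\Gamma$. Since $2q+d+1\le4\al/5$, it follows from \eqref{NR} and \eqref{Hess} that
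\begin{equation}\label{quartic}
|k\cdot\nabla h(I)|\ge\tfrac12|\phi(\bar n)|\ges\nm^{4\al/5}.
\end{equation}
This holds for $h=h_*$ on $D(c_0,b_0)$, and for $h=h_j$ on $D(c_j,b_j/4)$.

Let $j\ge1$, and consider a regular cell of level $j-1$. For a subcell of level $j$ with center $c$, let $\Ss$ be the set of harmonics $k$ such that
\begin{itemize}
\item $|k|\le L_j^2$,
\item at level $j$, $k$ has at least one large letter and at most five small letters,
\item $|k\cdot\nabla h_{j-1}(c)|\le2\gamma_j$.
\end{itemize}
We do not require $k$ to be admissible here. Note that $\Ss=-\Ss$. The subcell is \emph{resonant} if
\[
\sum_{k\in\Ss}e^{-\rho_j(k)}>e^{-2t_j}.
\]
It is \emph{regular} if it meets $\A$ and is not resonant.

By \eqref{Hess}, we have
\begin{equation}\label{var}
|k\cdot\nabla h_{j-1}(I)-k\cdot\nabla h_{j-1}(c)|\le2b_j|k|\le\gamma_j
\qquad\text{for }I\in D(c,b_j),\ |k|\le L_j^2 .
\end{equation}

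\begin{lemma}\label{LEM:prob}
Given that $I$ lies in a regular cell of level $j-1$, the conditional probability that its subcell of level $j$ is resonant is at most $b_j^{1/1000}$.
\end{lemma}

\begin{proof}
Once the cell of level $j-1$ is given, $h=h_{j-1}$ and $\rho_j$ are fixed, and the actions are still independent. Fix $k$ satisfying the first two conditions in the definition of $\Ss$. Among its large letters, choose $n$ with $|k_n|$ maximal. Then $|k|_\infty\le5|k_n|$. By \eqref{Ham} and \eqref{Hess},
\[
|\partial_{I_n}(k\cdot\nabla h)|\ge|k_n|-\tfrac1{10}|k|_\infty\ge\tfrac12
\]
throughout the cell. If $k\in\Ss$, then $|k\cdot\nabla h(I)|\le3\gamma_j$ by \eqref{var}. When the other actions are fixed, this confines $I_n$ to an interval of length $12\gamma_j$.

Since $n$ is large, $\s_n^2\ge a_n^2\ge\ell_{j-1}$. The conditional density of $I_n$ is therefore at most $e/\ell_{j-1}$. Thus the conditional probability that $k\in\Ss$ is
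\[
\les\gamma_j/b_{j-1}=L_j^3b_j^{1/51}.
\]
By (C$_{j-1}$), the conditional expectation of $\sum_{k\in\Ss}e^{-\rho_j(k)}$ obeys the same bound. Since $e^{-2t_j}=b_j^{0.018}$ and $\frac1{51}-0.018>\frac1{1000}$, Markov's inequality gives the result.
\end{proof}

\subsection{First step and general step}

We now establish (A$_j$), (B$_j$), and (C$_j$) on a regular cell of level $j$, with center $c$. Write $b=b_j$ and $L=L_j$, and use the norms of Lemma \ref{LEM:Lie}. Let $(h,R)=(h_*,R_*)$ if $j=0$, and $(h,R)=(h_{j-1},R_{j-1})$ if $j\ge1$. We will select a real-valued part $G$ of $R$ and put
\[
\chi=\sum_k\frac{i\,G_k(I)}{k\cdot\nabla h(I)}\,z^k .
\]
Then $\chi$ is real-valued and $\{h,\chi\}=-G$.

\smallskip
\noindent$\bullet$ \textbf{First step: $j=0$.}
Take $G=R_*$ and $\rho_1=\rho_0$. We have $W_0(e_n)\les\eps\jb{n}^{\frac{15}2(d+1)+q}$. By \eqref{quartic},
\[
\|R_*\|_{-1}\les\eps^4\sum_\Gamma\nm^{30(d+1)+4q-2\al/5}\les\eps^4 ,
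\]
because $30(d+1)+4q+3d\le63d+\frac{2\al}{15}<\frac{2\al}5$. For a quartic $k$, we also have $m(k)^2\les|k\cdot\nabla h_*(I)|$ on $D(c,b)$. Hence $\|\chi\|_1\les\eps^4$. Since $\eps^4\le b^{1.92}$, both norms are at most $b^{1.9}$.

\smallskip
\noindent$\bullet$ \textbf{General step: $j\ge1$.}
Let $G$ consist of the terms of $R$ whose harmonic $k$ satisfies $|k|\le L^2$, has at most five small letters, and does not belong to $\Ss$. Let $\rho_{j+1}$ be given by Lemma \ref{LEM:lower} with $\rho=\rho_j$ and $t=t_j$.

For the harmonics of $G$, we have $|k\cdot\nabla h|\ge\gamma_j$ on $D(c,b)$. If $k$ has a large letter, this follows from $k\notin\Ss$ and \eqref{var}. Otherwise $k$ is quartic, and it follows from \eqref{quartic}. Moreover, $|\nabla h(I)-\nabla h_*(c_0)|_\infty\le1$. Therefore
\[
m(k)^2\le1+L^2+|k\cdot\nabla h(I)|\le b^{-1}|k\cdot\nabla h(I)| .
\]
By (B$_{j-1}$), we have $\|R\|_{-1}\le b^{5/2}$, and so $\|\chi\|_1\le b^{3/2}$.

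Each remaining term of $R$ becomes smaller in the norm of level $j+1$. Indeed, the ratio $W_{j+1}(k)/W_j(k)$ is at most
\begin{itemize}
\item $e^{-2L}=b^2$, if $|k|>L^2$;
\item $b^{0.057}$, by \eqref{shrink}, if $k$ has at least six small letters;
\item $e^{-6t_j}=b^{0.054}$, if $k\in\Ss$.
\end{itemize}
Hence $\|R-G\|_{-1}'\le b^{2.554}$.

\smallskip
\noindent$\bullet$ \textbf{Conclusion of both steps.}
In each case (C$_j$) holds, and we have shown that
\begin{equation}\label{chi}
\|\chi\|_1\le b^{3/2},\qquad \|\chi\|_1\|R\|_{-1}\le b^{3.8},\qquad \|R-G\|_{-1}'\le b^{2.554}.
\end{equation}
Let $\Xi_j$ be the time-one map of $\chi$. Since $\{h,\chi\}=-G$, Taylor's formula gives
\[
(h+R)\circ\Xi_j=h+(R-G)+E,\qquad
E=\sum_{p\ge1}\Big(\frac{\ad^pR}{p!}-\frac{\ad^pG}{(p+1)!}\Big).
\]
By \eqref{Lie} and \eqref{chi}, we have $\|E\|_{-1}'\les L^3b^{2.8}\le b^{2.7}$.

Let $g_j=E_0$ be the zero harmonic of $E$, and let $R_j=R-G+E-E_0$. Then (A$_j$) holds, and
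\[
\|R_j\|_{-1}'\le b^{2.554}+b^{2.7}\le b^{2.55}=b_{j+1}^{5/2}.
\]
The second bound in (B$_j$) follows from \eqref{Lie} with $e=0$. This closes the induction.

\subsection{Displacement of the modes}

The norms above are much weaker than the Gaussian weights $\s_n^{-2}$. We recover these weights from the conservation of momentum.

\begin{lemma}\label{LEM:move}
Let $\chi$ be the generating function on a regular cell of level $j$, with center $c$, and let $b=b_j$. Suppose that $z\in\D(c,b/2)$ and
\begin{equation}\label{range}
\frac{\s_n^2}{2Mw_n}\le I_n(z)\le2Mw_n\s_n^2\qquad\text{for all }n .
\end{equation}
Then the Hamiltonian vector field of $\chi$ at $z$ satisfies
\[
|\dot I_n|\le\frac{b^{5/4}}{w_n},\qquad
\sum_n\s_n^{-2}|\dot I_n|\le b^{1/4},\qquad
\sum_n\Big|\frac{\dot z_n}{z_n}\Big|\le b^{1/4}.
\]
\end{lemma}

\begin{proof}
We have
\[
\dot I_n=i\sum_kk_n\chi_kz^k,\qquad
\frac{\dot z_n}{z_n}=-i\sum_k\Big(\partial_{I_n}\chi_k+\frac{k_n^-}{I_n}\chi_k\Big)z^k .
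\]
By \eqref{profile} and \eqref{range}, $|z_n|\le p_na_n\le r_{n,j}/w_n$. Hence $|z^k|\le W_j(k)/w^k$, and the first bound follows from \eqref{chi}.

Let $k$ be a harmonic of $\chi$, and let $n_*$ be a letter of $k$ minimizing $a_n$. Since $k$ is admissible, one of the remaining letters $n'$ satisfies $\jb{n_*}\le L_j^2\jb{n'}$. By \eqref{profile}, $a_{n'}\les L_j^{2s_1}a_{n_*}$. For these two letters, we use $|z_n|\le p_na_n$ and $r_{n,j}\ge w_np_nb^{1/2}$. This gives
\[
|z^k|\les L_j^{2s_1}\,\frac{a_{n_*}^2}{b}\,\frac{W_j(k)}{w^k}.
\]
For every letter $n$ of $k$, we have $\s_n\ge a_{n_*}$ and $w_n\le w^k$. Therefore
\[
\sum_n\sum_k\frac{w_n}{\s_n^2}\,|k_n|\,|\chi_kz^k|\les L_j^{2s_1+2}b^{-1}\|\chi\|_1\le L_j^{2s_1+2}b^{1/2}.
\]
This proves the second bound. By \eqref{range}, it also controls the terms $k_n^-\chi_k/I_n$ in the third. Finally, Cauchy's estimate on the polydisc gives $\sum_n|\partial_{I_n}\chi_k|\le2b^{-1}\sup|\chi_k|$. So the remaining terms contribute $O(b^{1/2})$.
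\end{proof}

\subsection{Proof of Proposition \ref{PROP:tori}}

Let $J\ge N$ be a large integer, to be chosen in terms of $N$. Let $\G$ be the set of $I\in\A$ such that, for each $j\le J$, the cell of level $j$ containing $I$ is regular and
\begin{equation}\label{layer}
\dist\big(I_n,\{\ell_j,2\ell_j,\dots\}\big)>2b_j^{5/4}/w_n\qquad\text{for all }n .
\end{equation}

An exponential variable, of any mean, lies within $\eta\le\ell/2$ of $\{\ell,2\ell,\dots\}$ with probability at most $2\eta/\ell$. Hence \eqref{layer} fails at level $j$ with probability $O(b_j^{1/4})$. By Lemma \ref{LEM:prob}, the complement of $\G$ has probability at most
\[
\frac\dl2+\sum_{j\ge0}\big(b_j^{1/1000}+Cb_j^{1/4}\big)\le\dl .
\]
For $I=I(z)\in\G$, define $\Psi(z)=\Psi_J(z)$ and $\omega(I)=\nabla h_J(I)$, using the cells which contain $I$.

\smallskip
\noindent$\bullet$ \textbf{Property (i) and injectivity.}
Set $z^{(j)}=\Xi_j\circ\dots\circ\Xi_J(z)$. We apply Lemma \ref{LEM:move} along these flows, starting from $\Xi_J$. The total relative change of each mode is $O(b_0^{1/4})$, so \eqref{range} persists by a continuity argument. Summing the bounds of the lemma over the levels gives (i), as well as
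\[
|I_n(z^{(j)})-I_n(z)|\le2b_j^{5/4}/w_n .
\]
By \eqref{layer}, $I(z^{(j)})$ and $I(z)$ lie in the same cell of level $j$. Consequently, $z^{(j)}$ determines $\Xi_j$, and hence $z^{(j+1)}$. It follows that $\Psi(z)=z^{(0)}$ determines $z$. Thus $\Psi$ is injective. It preserves the Lebesgue measure because it is symplectic over each cell of level $J$.

\smallskip
\noindent$\bullet$ \textbf{Property (ii).}
Let $F^n=z_n\circ\Psi_J$. Then $\widehat U_{I,n}(k)=F^n_k(I)\prod_{n'}I_{n'}^{|k_{n'}|/2}$. Since $I_{n'}^{1/2}\le r_{n',J+1}/w_{n'}$, the bound (B$_J$) gives (ii) with $C_n=2W_0(e_n)$.

\smallskip
\noindent$\bullet$ \textbf{Property (iii).}
The first bound follows from \eqref{Hess}. Given $k\ne0$, choose $j\ge1$, independent of $N$, such that all the letters of $k$ are large at level $j$, $|k|\le L_j^2$, and $\rho_0(k)<2t_j$. Let $N\ge j$ be so large that $k$ is supported in $\Z_N$.

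Since $\rho_j\le\rho_0$ and the cell of level $j$ is not resonant, we have $k\notin\Ss$. Hence $|k\cdot\nabla h_{j-1}(c_j)|>2\gamma_j$. On the other hand,
\[
|\omega(I)-\nabla h_{j-1}(c_j)|_\infty\le2b_j+\sum_{i\ge j}4b_i^{3/2}\le3b_j .
\]
Therefore $|k\cdot\omega(I)|\ge\gamma_j$.

\smallskip
\noindent$\bullet$ \textbf{Property (iv).}
The curve $t\mapsto(\sqrt{I_n}e^{i(\theta_n-t\omega_n)})_n$ is an orbit of $h_J$. Since $\Psi_J$ is symplectic,
\[
\{F^n,h_J\}=-i(\partial_{\bar z_n}H)\circ\Psi_J-\{F^n,R_J\}.
\]
Thus $U_I(\theta-t\omega)$ solves the truncated equation with the error $\{F^n,R_J\}$.

We estimate this error pointwise by \eqref{bracket}, Cauchy's estimate, and (B$_J$). The factors $|k|$, $|l|$, and $m(l)\le C_N(1+|l|)$ are absorbed by the exponentials in $W_{J+1}$. The actions are bounded below in terms of $N$, by \eqref{defA}. We obtain
\[
|\{F^n,R_J\}|\le C_Nb_J^{-1}b_{J+1}^{5/2}\le C_Nb_J^{3/2},
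\]
where $C_N$ does not depend on $J$. For fixed $N$, the truncated vector field is Lipschitz on bounded sets, and its flow conserves the mass. Gronwall's inequality therefore gives (iv) once $J$ is large enough.

This completes the proof of Proposition \ref{PROP:tori}. \qed

\begin{thebibliography}{99}

\bibitem{Ar} V.I.~Arnold, \emph{Proof of a theorem of A.N.~Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian}, Russian Math. Surveys 18 (1963), no.~5, 9--36.

\bibitem{BC} J.~Bernier, N.~Camps, \emph{Long time stability for cubic nonlinear Schr\"odinger equations on non-rectangular flat tori}, preprint, 2024.

\bibitem{BGR} J.~Bernier, B.~Gr\'ebert, T.~Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

\bibitem{BP} J.~Bernier, M.~Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

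\bibitem{BCGP} L.~Biasco, L.~Corsi, G.~Gentile, M.~Procesi, \emph{Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, preprint, 2024.

\bibitem{BMP} L.~Biasco, J.E.~Massetti, M.~Procesi, \emph{Small amplitude weak almost periodic solutions for the 1D NLS}, Duke Math. J. 172 (2023), 2643--2714.

\bibitem{BO93} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BO94} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{BO05} J.~Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005), 62--94.

\bibitem{BGK} J.~Bricmont, K.~Gaw\c{e}dzki, A.~Kupiainen, \emph{KAM theorem and quantum field theory}, Comm. Math. Phys. 201 (1999), 699--727.

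\bibitem{CCW} A.~Carbery, M.~Christ, J.~Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. 12 (1999), 981--1015.

\bibitem{CP} L.~Chierchia, P.~Perfetti, \emph{Second order Hamiltonian equations on $\T^\infty$ and almost-periodic solutions}, J. Differential Equations 116 (1995), 172--201.

\bibitem{CG} K.~Chouk, M.~Gubinelli, \emph{Nonlinear PDEs with modulated dispersion I: nonlinear Schr\"odinger equations}, Comm. Partial Differential Equations 40 (2015), 2047--2081.

\bibitem{Cong} H.~Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation}, Math. Ann. 390 (2024), 671--719.

\bibitem{FT} J.~Forlano, L.~Tolomeo, \emph{Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schr\"odinger equations}, arXiv:2205.11453.

\bibitem{FSW} J.~Fr\"ohlich, T.~Spencer, C.E.~Wayne, \emph{Localization in disordered, nonlinear dynamical systems}, J. Statist. Phys. 42 (1986), 247--274.

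\bibitem{Kuk} S.B.~Kuksin, \emph{Fifteen years of KAM for PDE}, Amer. Math. Soc. Transl. Ser.~2, 212 (2004), 237--258.

\bibitem{KP} S.B.~Kuksin, J.~P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996), 149--179.

\bibitem{OS} T.~Oh, K.~Seong, \emph{Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation in negative Sobolev spaces}, arXiv:2012.06732.

\bibitem{OST} T.~Oh, P.~Sosoe, N.~Tzvetkov, \emph{An optimal regularity result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation}, J. \'Ec. polytech. Math. 5 (2018), 793--841.

\bibitem{OTz} T.~Oh, N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation}, Probab. Theory Related Fields 169 (2017), 1121--1168.

\bibitem{OTzW} T.~Oh, N.~Tzvetkov, Y.~Wang, \emph{Solving the 4NLS with white noise initial data}, Forum Math. Sigma 8 (2020), e48.

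\bibitem{Pos} J.~P\"oschel, \emph{Small divisors with spatial structure in infinite dimensional Hamiltonian systems}, Comm. Math. Phys. 127 (1990), 351--393.

\bibitem{TT} H.~Takaoka, Y.~Tsutsumi, \emph{Well-posedness of the Cauchy problem for the modified KdV equation with periodic boundary condition}, Int. Math. Res. Not. 2004, no.~56, 3009--3040.

\bibitem{TL} Z.~Tong, Y.~Li, \emph{What is the fate of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations?}, arXiv:2610.22072.

\bibitem{Tz} N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for one dimensional Hamiltonian PDE's}, Forum Math. Sigma 3 (2015), e28.

\bibitem{WY} Y.~Wu, X.~Yuan, \emph{On the construction of almost periodic solutions for the derivative nonlinear Schr\"odinger equation}, arXiv:2604.23202.

\bibitem{Y} L.C.~Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936), 251--282.

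\end{thebibliography}

\end{document}
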